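\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\De}{\Delta}
\newcommand{\Db}{\overline{\Delta}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\wh}{\widehat}
\newcommand{\gh}{{\widehat g}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\stopthm}{\hfill$\square$\medskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
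\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Boundary Operators and $Q$-Curvature]{Boundary Operators for the
GJMS Operators and $Q$-Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}\label{intro}

The search for conformally covariant boundary conditions for the higher
order conformal Laplacians goes back to the work of Chang and Qing
\cite{CQ} on the Paneitz operator. Complete systems of such conditions are
known for the GJMS operators of orders two and four, but in higher order
only under restrictions on the geometry at the boundary. The purpose of
this paper is to construct a complete system for every GJMS operator on an
arbitrary manifold with boundary, and to obtain from it the boundary term
for Branson's $Q$-curvature in every even dimension. One of our methods is
adapted from those used by Graham in \cite{G} to study the renormalized
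volume coefficients.

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\geq 3$ with
boundary $\Si$, and let $y$ be the distance to $\Si$. The operator
$P_{2k}$ of \cite{GJMS} is defined for all $k\geq1$ if $n$ is odd and for
$k\leq n/2$ if $n$ is even. Its leading term is $(-\De)^k$, it is formally
self-adjoint \cite{GZ}, and for $\gh=e^{2\om}g$ it satisfies
$$
\wh P_{2k}(e^{w\om}u)=e^{(w-2k)\om}P_{2k}u,\qquad w=k-n/2.
$$
The Green form $\int_M(uP_{2k}v-vP_{2k}u)$ is therefore conformally
invariant. It is an integral over $\Si$ of products of normal derivatives
of $u$ and $v$, and these are not separately covariant. The problem is to
replace them by covariant operators in such a way that the Green form is
as simple as that of $d^{2k}/dy^{2k}$.

To state it precisely, we say that a natural boundary operator
$B:C^\infty(M)\to C^\infty(\Si)$ has {\it level} $j$ if each of its terms
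contains a total of $j$ derivatives of the metric and the function. It is
{\it monic} if $B-\pa_y^j$ involves fewer than $j$ normal derivatives of
the function, and {\it covariant on weight} $w$ if
$$
\wh B(e^{w\om}u)=e^{(w-j)\om}Bu .
$$
One asks for monic covariant operators $B_0,\ldots,B_{2k-1}$ such that
\begin{equation}\label{green}
\int_M\left(uP_{2k}v-vP_{2k}u\right)
=\sum_{j=0}^{2k-1}(-1)^{k+j+1}\int_\Si B_ju\,B_{2k-1-j}v .
\end{equation}
Equivalently, the conformally invariant Dirichlet form
$$
\int_M uP_{2k}v+\sum_{j=0}^{k-1}(-1)^{k+j}\int_\Si B_ju\,B_{2k-1-j}v
$$
should be symmetric.

For $k=1$ the answer is the conformal Robin operator, familiar from the
Yamabe problem on manifolds with boundary \cite{E}. For $k=2$, Chang and
Qing found the third order operator when $n=4$, and Case \cite{C1} found a
complete system for general $n$. Case and Luo \cite{CL} treated $k=3$ for a
class of manifolds with umbilic boundary which includes the compactified
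Poincar\'e--Einstein manifolds. All orders have been treated on the
half-space by Case \cite{C2} and in the Poincar\'e--Einstein setting by
Flynn, Lu and Yang \cite{FLY}.

The closest results for a general boundary come from tractor calculus.
Branson and Gover \cite{BG} constructed invariant self-adjoint boundary
problems for their own conformal powers of the Laplacian, under
restrictions which exclude the critical order $2k=n$ in the general curved
case. Gover and Peterson \cite{GP} constructed families of covariant
boundary operators which do reach the critical order, together with
associated curvatures and Dirichlet-to-Neumann operators. To our
knowledge, however, \eqref{green} was not known on a general manifold with
boundary for any $k\geq 3$.

\begin{theorem}\label{main}
Let $k\geq1$, with $k\leq n/2$ if $n$ is even. There are monic natural
boundary operators $B_j$ of level $j$, $0\leq j\leq 2k-1$, covariant on
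weight $k-n/2$, such that \eqref{green} holds on every compact
$n$-dimensional Riemannian manifold with boundary.
\end{theorem}

\begin{corollary}\label{bvp}
For each $j<k$, choose one of $B_j$ and $B_{2k-1-j}$. Each of the
resulting $2^k$ boundary problems for $P_{2k}$ is elliptic, self-adjoint
and conformally invariant. Suppose the problem defined by
$B_0,\ldots,B_{k-1}$ has trivial kernel. For $j<k$, set
$\mathcal N_jf=B_{2k-1-j}u$, where $P_{2k}u=0$ and $B_iu=\delta_{ij}f$ for
$i<k$. Then $\mathcal N_j$ is a self-adjoint, conformally covariant
pseudodifferential operator on $\Si$ whose principal symbol is a nonzero
multiple of $|\xi|^{2k-1-2j}$.
\end{corollary}

We give two constructions of the $B_j$. They overlap when $2k<n$, and
together they prove Theorem~\ref{main}. The first rests on the main idea
of \cite{G}. Graham showed that the coefficients of the ambient metric can
be assembled from the Schouten tensor and from tensors whose
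transformation laws contain only first derivatives of $\om$. At a boundary
point there are analogous building blocks whose laws contain only the
tangential gradient of $\om$. Covariance then amounts to $n-1$ linear
equations with commuting operators, and these can be solved by the
Poincar\'e lemma. This proves Theorem~\ref{main} for $2k\neq n$.

In the second construction, as in \S3 of \cite{G}, a Poincar\'e metric
is held fixed while its defining function varies. We extend $\Si$ to a
formally minimal hypersurface in the Poincar\'e metric of $(M,g)$, which we
call the wall. The $B_j$ are read off from the Cauchy data on the wall of a
formal eigenfunction, and \eqref{green} is the logarithmic term in Green's
identity for the region behind the wall. This covers $2k\leq n$, and it
gives three further results.

The first concerns general weights. On the half-space, Juhl \cite{J} found
a covariant boundary operator of each level which depends polynomially on
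the weight and factors through powers of the Laplacians of $\R^n$ and of
$\R^{n-1}$ at two sequences of weights. He posed the problem of finding
curved versions. Constructions for general hypersurfaces are given in
\cite{J}, \cite{GP} and \cite{JO}, but we know of none in all the levels
below which retains both sequences of factorizations. Set
\begin{equation}\label{pi}
\pi_j(w)=\prod_{0\leq l<j,\ l\equiv j\ (2)}(j+l+1-n-2w),
\end{equation}
and let $\overline P_{2l}$ denote the extrinsic GJMS operators of $\Si$
defined by Case, Graham and Kuo \cite{CGK}.

\begin{theorem}\label{families}
For $0\leq j\leq n-1$ there is a natural boundary operator $D_j(w)$ of
level $j$, polynomial in $w$ and covariant on weight $w$, in which the
coefficient of $\pa_y^j$ is $\pi_j(w)$. For $1\leq l\leq j/2$, the
following hold up to nonzero constant factors:
\begin{alignat}{2}
D_j(w)&=D_{j-2l}(w-2l)\,P_{2l}&\qquad&\text{if }w=l-n/2,\label{fact1}\\
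D_j(w)&=\overline P_{2l}\,D_{j-2l}(w)&&\text{if }w=j-l-(n-1)/2.
\label{fact2}
\end{alignat}
If $2k\leq n$, then Theorem~\ref{main} holds with $B_j=D_j(w)/\pi_j(w)$,
$w=k-n/2$.
\end{theorem}

The other two results concern the critical case $n=2k$. Recall that
Branson's $Q$-curvature \cite{B} satisfies $e^{n\om}\wh Q=Q+P_n\om$. Chang
and Qing found a boundary curvature for $n=4$ which obeys a similar linear
law and makes the total $Q$-curvature conformally invariant. Curvatures
with linear laws were found in higher dimensions in \cite{GP}, and
\cite{CL} gives the full analogue for $n=6$ in the class considered there.
We obtain it without restriction. Here $v_k$ is the $k$-th renormalized
volume coefficient, normalized as in \cite{G}.

\begin{theorem}\label{T}
Let $n=2k$ and let the $B_j$ be as in Theorem~\ref{families}. There are
natural boundary scalars $T_j$ such that
\begin{equation}\label{Tlaw}
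e^{j\om}\wh T_j=T_j+B_j\om,\qquad 1\leq j\leq n-1 .
\end{equation}
There is also a natural boundary scalar $b$ such that
\begin{equation}\label{total}
\int_MQ+(-1)^k\int_\Si T_{n-1}
=2^{k-1}k!\,(k-1)!\left(\int_Mv_k+\int_\Si b\right),
\end{equation}
and this quantity is conformally invariant. If $g$ is locally conformally
flat and $\Si$ is umbilic, it equals $\frac12(n-1)!\Vol(S^n)\chi(M)$.
\end{theorem}

McKeown \cite{M} extended the Chang--Qing theory to four-manifolds with a
corner of codimension two. The wall construction applies in all even
dimensions and to corners of every codimension.

\begin{theorem}\label{corners}
Let $n=2k$ and let $M$ be a compact manifold with corners whose boundary
hypersurfaces are embedded. On each face $F$ of dimension $d$,
$1\leq d\leq n-1$, there are a locally determined scalar $T_F$ and linear
differential operator $B_F$ such that $e^{d\om}\wh T_F=T_F+B_F\om$ and
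$$
\int_MQ+\sum_F\int_FT_F
$$
is conformally invariant. If $d=n-1$, then $T_F=(-1)^kT_{n-1}$.
\end{theorem}

The formal theory of minimal hypersurfaces used here is due to Graham and
Witten \cite{GW}. Regions bounded by such a hypersurface have been used in
low dimensions to compute boundary anomalies \cite{AS} and renormalized
volumes \cite{GMT}. The device of removing divergent terms by a polynomial
in the Laplacian appears in \cite{CKLTY}. We do not address positivity of
the Dirichlet form, which would be needed for trace inequalities like
those of \cite{C1}, \cite{CL} and \cite{FLY}.

\section{First Order Laws}\label{first}

In this section we introduce the building blocks and use them to construct
monic covariant operators. We then correct these operators so that
\eqref{green} holds, which proves Theorem~\ref{main} for $2k\neq n$. The
section ends with the proof of Corollary~\ref{bvp}.

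Set $m=n-1$. Fix $p\in\Si$ and an orthonormal frame of $T_p\Si$. These
determine coordinates $(x,y)$, where the $x^b$ are geodesic normal
coordinates on $\Si$, extended to be constant along normal geodesics. A
{\it natural polynomial} is a polynomial in the derivatives at the origin
of the coefficients of $g$. A natural boundary operator is an
$O(m)$-invariant expression
\begin{equation}\label{operator}
\sum c_{\alpha i}\,\pa_x^\alpha\pa_y^iu(0)
\end{equation}
whose coefficients are natural polynomials. When $g$ is rescaled with
$\om(p)=0$ we keep the same frame. The Taylor coefficients of the new
coordinates are then polynomials in those of $g$ and $\om$, and levels are
preserved if the derivatives of $\om$ are counted too.

Let $\sP$ be the Schouten tensor of $g$ and let $H$ be the mean curvature
of $\Si$, normalized to be $1$ for the unit ball. The following is the
boundary version of a normalization of the scale used in Chapter 8 of
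\cite{FG2}.

\begin{definition}
The metric $g$ is {\it normal} at $p$ if $H(p)=0$ and the total
symmetrization of $\nabla^l\sP$ vanishes at $p$ for all $l\geq0$.
\end{definition}

\begin{proposition}\label{normal}
For each $g$ and $a\in T_p^*\Si$ there is a unique Taylor series $\om$ at
$p$ such that $\om(p)=0$, $d\om|_{T_p\Si}=a$, and $e^{2\om}g$ is normal at
$p$. Its coefficients are polynomials in $a$ and the derivatives of $g$.
\end{proposition}
\begin{proof}
At $p$ we have $\wh H=H-\pa_y\om$, so the first condition fixes
$\pa_y\om(p)$. The symmetrization of $\wh\nabla^l\wh\sP$ is
$-\pa^{l+2}\om$ plus a polynomial in the derivatives of $g$ and the
derivatives of $\om$ of order at most $l+1$. The higher derivatives of
$\om$ are therefore determined by induction.
\end{proof}

Fix a weight $w$. Let $\cR$ be the algebra of restrictions of natural
polynomials to normal metrics, and let $\cD$ be the free $\cR$-module of
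expressions \eqref{operator} with coefficients in $\cR$. No
$O(m)$-invariance is required here. Both spaces are graded by level, with
finite-dimensional pieces.

For $g$ normal, let $a\in\R^m$ act by
$(g,u)\mapsto(e^{2\om}g,e^{w\om}u)$, with $\om$ as in
Proposition~\ref{normal}. Tangential gradients add under composition, so
this is a polynomial action of the abelian group $\R^m$. Its generators
$K^1,\ldots,K^m$ act on $\cR$ and $\cD$. They commute, obey the Leibniz
rule, lower the level by one, and transform as a vector under $O(m)$.

We extend each $B\in\cD$ to arbitrary metrics by first rescaling $(g,u)$
according to Proposition~\ref{normal} with $a=0$. These extensions are our
building blocks. The normalization of $e^{2\om}g$ differs from that of $g$
by a constant factor and the action of $a=d\om|_{T_p\Si}$. So if $B$ has
level $j$, then
\begin{equation}\label{law}
\wh B(e^{w\om}u)=e^{(w-j)\om}\big(\exp(\om_bK^b)B\big)u .
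\end{equation}
Like the law for the extended obstruction tensors in Proposition 2.5 of
\cite{G}, this is polynomial in the first derivatives of $\om$ and contains
no higher ones. In particular, an $O(m)$-invariant element of $\cD$
annihilated by all the $K^b$ defines a covariant natural boundary
operator.

The next lemma is a form of the known irreducibility criterion for scalar
generalized Verma modules. For the role of these modules in conformal
geometry, see \cite{ES}. Let $V_\delta$ be the space of functionals
$f\mapsto q(\pa)f(0)$ on densities of weight $\delta$ on flat $\R^m$, where
$q$ is a polynomial. The group $\R^m$ acts on it by special conformal
transformations.

\begin{lemma}\label{verma}
Suppose that
\begin{equation}\label{generic}
\delta\notin\{0,1,2,\ldots\},\qquad \delta+m/2\notin\{1,2,\ldots\}.
\end{equation}
Then there is a graded isomorphism $V_\delta\cong\R[a_1,\ldots,a_m]$ which
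carries $K^b$ to $\pa/\pa a_b$.
\end{lemma}
\begin{proof}
The element $a$ takes the constant density $1$ to
$f_a=(1+a\cdot x+\frac14|a|^2|x|^2)^\delta$. The map
$q\mapsto q(\pa)f_a(0)$ carries $K^b$ to $\pa/\pa a_b$ because the group is
abelian. The part of $f_a$ of degree $d$ in $x$ is a nonzero multiple of
$|a|^d|x|^dC_d^{-\delta}(\cos\theta)$, where $C_d^{-\delta}$ is a Gegenbauer
polynomial and $\theta$ is the angle between $a$ and $x$. By Gegenbauer's
connection formula, its component along the zonal harmonic of degree
$d-2s$ is a nonzero multiple of $(-\delta)_{d-s}(1-\delta-m/2)_s$, where
$(\cdot)_s$ is the rising factorial. None of these numbers vanishes under
\eqref{generic}, so the map is bijective in each degree.
\end{proof}

\begin{proposition}\label{monic}
Suppose that \eqref{generic} holds for $\delta=w-i$, $0\leq i<j$. Then
there is a monic natural boundary operator $A_j$ of level $j$ which is
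covariant on weight $w$.
\end{proposition}
\begin{proof}
Let $\cD_i\subset\cD$ consist of the elements which vanish whenever
$u=O(y^i)$. These are the expressions with fewer than $i$ normal
derivatives, and they are preserved by the $K^b$. Call a module {\it exact}
if every system $K^bB=C^b$ in it with $K^bC^c=K^cC^b$ has a solution. The
module $\R[a]$ is exact by the Poincar\'e lemma. A module is also exact if
it has an invariant filtration, finite in each level, with exact
quotients. We claim that $\cD_j$ is exact.

Filter $\cD_j$ first by the $\cD_i$. Let $\fm\subset\cR$ be the ideal of
elements of positive level, which are those vanishing at the flat
half-space. The flat half-space is fixed by $\R^m$, so $\fm$ is invariant,
and we can filter $\cD_{i+1}/\cD_i$ by the powers of $\fm$. In the flat
case, if $u=y^if+O(y^{i+1})$, then $f$ transforms as a density of weight
$w-i$ on $\R^m$. The quotients are therefore the tensor product modules
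$(\fm^s/\fm^{s+1})\otimes V_{w-i}$. Finally, filter these by the level of
the first factor. The resulting quotients are direct sums of copies of
$V_{w-i}$, so the claim follows from Lemma~\ref{verma}.

Now $C^b=K^b\big(\pa_y^ju(0)\big)$ has level $j-1$, so it lies in $\cD_j$.
It satisfies the compatibility condition because the $K^b$ commute. Hence
$C^b=K^bB$ for some $B\in\cD_j$ of level $j$. After averaging over $O(m)$
we may assume that $B$ is invariant. By \eqref{law}, the extension of
$\pa_y^ju(0)-B$ is the required operator.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{main} for $2k\neq n$}.
Let $w=k-n/2$. The number $w-i+m/2=k-i-\frac12$ is never an integer. The
number $w-i$ is a half-integer if $n$ is odd and is negative if $n$ is
even. So Proposition~\ref{monic} provides $A_0,\ldots,A_{2k-1}$. Since
these are monic, $\pa_y^ju|_\Si$ is a combination of $A_0u,\ldots,A_ju$
whose coefficients are natural tangential differential operators. In
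particular, the $A_ju$ can be prescribed arbitrarily.

Integration by parts now gives
$$
\int_M\left(uP_{2k}v-vP_{2k}u\right)
=\sum_{i+j\leq2k-1}\int_\Si A_iu\;\Om_{ij}A_jv,
$$
where $\Om_{ij}$ is a natural tangential operator of level $2k-1-i-j$. The
$\Om_{ij}$ are uniquely determined by this identity. The left side is skew
and conformally invariant, so $\Om_{ji}^*=-\Om_{ij}$, and $\Om_{ij}A_j$ is
covariant on weight $w$. The operators of level zero come from the term
$(-1)^k\pa_y^{2k}$ in $P_{2k}$, and they are
$\Om_{i,2k-1-i}=(-1)^{k+i+1}$. For $i<k$ set $B_i=A_i$ and
$$
B_{2k-1-i}=(-1)^{k+i+1}\Big(\sum_{j\geq k}\Om_{ij}A_j
+\frac12\sum_{j<k}\Om_{ij}A_j\Big).
$$
These operators are monic and covariant. No $\Om_{ij}$ occurs with both
$i,j\geq k$, so the Green form equals
$$
\sum_{i<k}(-1)^{k+i+1}\int_\Si
\left(B_iu\,B_{2k-1-i}v-B_iv\,B_{2k-1-i}u\right).
$$
This is \eqref{green}.
\stopthm

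The last step uses only that the $A_j$ are monic and covariant. It thus
applies also to the operators of \cite{BG} and \cite{GP} whenever they have
full normal order, and to any formally self-adjoint natural covariant
operator with the same leading term as $P_{2k}$.

The following numbers will be used in the rest of the paper:
\begin{equation}\label{lambda}
\la_j=(j-w)(j-w-n+1),\qquad \la_j-\la_l=(j-l)(j+l+1-n-2w).
\end{equation}
If $w=k-n/2$, then $\la_j=\la_l$ exactly when $l=j$ or $l=2k-1-j$. We write
$\Db$ for the Laplacian of $\Si$.

\medskip\noindent
{\it Proof of Corollary~\ref{bvp}}.
We assume Theorem~\ref{main}, whose critical case is proved in
\S\ref{walls}. The principal part of $B_j$ is its value on the flat
half-space, so we compute there. Let
$$
\cC=(y\pa_y-w)(y\pa_y-w-n+1)+y^2\Db .
$$
This is the hyperbolic Laplacian conjugated by $y^{w}$, so it commutes with
the M\"obius group of the half-space acting on densities of weight $w$.
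Thus $B_j\cC-\la_jB_j$ is M\"obius covariant, and it has no $\pa_y^j$ term.
Suppose it were nonzero. Its term of highest normal order would be a
multiple of $\Db^l\pa_y^i$ with $l\geq1$, and then $\Db^l$ would be
M\"obius covariant on weight $w-i$. This requires $w-i+m/2=l$, which is
impossible. Hence $B_j\cC=\la_jB_j$.

For $\xi\neq0$ and $j<k$, the function
$$
e_j=y^{k-1/2}K_{k-j-1/2}(|\xi|y)\,e^{\sqrt{-1}\,\xi\cdot x}
$$
satisfies $\cC e_j=\la_je_j$, where $K_\nu$ is the modified Bessel
function. The factorization $y^{2k}\De^k=\prod_{j<k}(\cC-\la_j)$ shows that
the $e_j$ are a basis of the decaying solutions of $\De^ku=0$ with
frequency $\xi$. We have $B_ie_j=0$ unless $i=j$ or $i=2k-1-j$.

Since $K_\nu$ is a nonzero multiple of $I_{-\nu}-I_\nu$, the parts of $e_j$
of the two parities in $y$ begin with nonzero multiples of $y^j$ and
$y^{2k-1-j}$. The flat operator $B_i$ is monic and contains only normal
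derivatives of the parity of $i$. So $B_je_j$ and $B_{2k-1-j}e_j$ are both
nonzero, and their ratio is a constant times $|\xi|^{2k-1-2j}$. This gives
the Lopatinski--Shapiro condition for each of the $2^k$ problems, as well
as the symbol of $\mathcal N_j$. Self-adjointness follows from
\eqref{green} and elliptic regularity, and the invariance statements
follow from the covariance of $P_{2k}$ and the $B_j$.
\stopthm

\section{Minimal Walls}\label{walls}

We first describe the wall and use it to define the operators $D_j(w)$.
Then we compute the logarithmic term in Green's identity, which proves
Theorem~\ref{families} and completes the proof of Theorem~\ref{main}.
Theorems~\ref{T} and \ref{corners} follow by applying the same computation
to a function with a logarithmic singularity. We finish with formulae in
low levels.

Extend $g$, and all functions on $M$, smoothly across $\Si$. Let
$g_+=r^{-2}(dr^2+h_r)$ be a Poincar\'e metric for $g$, as in \S2 of
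\cite{G}. The family $h_r$ is even in $r$ and $h_0=g$. Its Taylor
coefficients are natural tensors of $g$ to all orders if $n$ is odd. If $n$
is even, this holds below order $n$ and for the trace at order $n$.

If $\gh=e^{2\om}g$, then the same $g_+$ is a Poincar\'e metric for $\gh$ in
new coordinates. The proof of Theorem 3.1 of \cite{G} shows that the change
of coordinates is generated by
\begin{equation}\label{field}
-\om\,r\pa_r+\Big(\int_0^rs\,h_s^{ij}\,ds\Big)\om_j\,\pa_i .
\end{equation}
This vector field is invariant under $r\mapsto-r$. Consequently the space
$\cE$ of smooth functions with even Taylor series in $r$ does not depend on
the choice of metric in the conformal class. Moreover $\wh r/r\in\cE$, with
boundary value $e^\om$.

\begin{definition}
A {\it wall} is a hypersurface $S=\{y=\phi(x,r)\}$, with $\phi$ even in $r$
and $\phi(x,0)=0$, whose mean curvature with respect to $g_+$ is $O(r^n)$.
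We denote by $W$ the region $\{y\geq\phi\}$, continued over the rest of
$M$, and by $N$ the unit normal of $S$ pointing into $W$.
\end{definition}

Adding $r^a\psi(x)$ to $\phi$ changes the mean curvature by a nonzero
constant times $a(a-n-1)r^{a-1}\psi$, up to higher order terms. So walls
exist, and $\phi$ is determined modulo $O(r^{n+1})$; see \cite{GW}. The
definition is conformally invariant by the discussion of \eqref{field}.

Under dilation of $(x,y,r)$, the coefficient of $r^a$ in $h_r$ has level
$a$, and that in $\phi$ has level $a-1$. Hence
\begin{equation}\label{levels}
\text{every undetermined coefficient of $h_r$ or $\phi$ has level at least
$n$.}
\end{equation}
Using $(x,r)$ as coordinates on $S$, we have $N=r(\pa_y+O(r))$, and $N$ maps
$r^a\cE$ to $r^{a+1}\cE$. The volume form of $S$ is
$r^{-n}(1+O(r^2))\,dr\,dv_\Si$. The Laplacian $\De_S$ of the induced metric
preserves $r^a\cE$ and multiplies the leading coefficient by $a(a-n+1)$.

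Next we recall the formal eigenfunctions of the Laplacian $\De_+$ of $g_+$
from \cite{GZ}. Given $u$ and $w$, the equation $(\De_+-w(w+n))U=0$ for
$$
U=r^{-w}\left(u+r^2u_2+r^4u_4+\cdots\right)
$$
determines $4s(w+n/2-s)u_{2s}$ in terms of the earlier coefficients. Thus
$u_{2s}=c_s(w)\De^su$ plus terms of lower order, where
$$
c_s(w)^{-1}=4^ss!\prod_{l=1}^s(w+n/2-l),
$$
and $u_{2s}/c_s(w)$ is polynomial in $w$. If $w=k-n/2$, the recursion stops
after $u_{2k-2}$, and
\begin{equation}\label{obstruction}
(\De_+-w(w+n))U=r^{2k-w}\left(\ka_kP_{2k}u+O(r^2)\right),\qquad
\ka_k=\frac{(-1)^k}{4^{k-1}(k-1)!^2}.
\end{equation}
For this weight, $c_s=(k-s-1)!/(4^ss!\,(k-1)!)$, so that
\begin{equation}\label{cc}
c_s\,c_{k-1-s}=(-1)^k\ka_k,\qquad 0\leq s\leq k-1 .
\end{equation}
The operator $\overline P_{2l}$ of \cite{CGK} is the corresponding
obstruction for $\De_S$.

Fix $j\leq n-1$, set $i=\lfloor j/2\rfloor$, and solve for $U$ through
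$u_{2i}$. Let
$$
F=U|_S\quad\text{if $j$ is even},\qquad F=NU\quad\text{if $j$ is odd},
$$
and set
$$
\Pi_j=\prod_{0\leq l<j,\ l\equiv j\ (2)}(\De_S-\la_l).
$$
The factor $\De_S-\la_l$ maps $r^{l-w}\cE$ into $r^{l+2-w}\cE$. Therefore
$\Pi_jF\in r^{j-w}\cE$, and we may define $D_j(w)$ by
\begin{equation}\label{Ddef}
\Pi_jF=2^ii!\,c_i(w)\,r^{j-w}\left(D_j(w)u+O(r^2)\right).
\end{equation}

\begin{proposition}\label{Dprop}
$D_j(w)$ is a natural boundary operator of level $j$, polynomial in $w$ and
covariant on weight $w$. Its coefficient of $\pa_y^j$ is $\pi_j(w)$, and it
satisfies \eqref{fact1} and \eqref{fact2}.
\end{proposition}
\begin{proof}
The coefficient of $r^{j-w}$ in $\Pi_jF$ is linear in the derivatives of
$u$ and polynomial in those of $h_r$ and $\phi$. By dilation it has level
$j$. It is therefore natural by \eqref{levels}, and it is unaffected by the
terms of $U$ beyond $u_{2i}$. It is $c_i(w)$ times a polynomial in $w$,
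because this is true of $u_{2s}$ for $s\leq i$.

The same $g_+$, $S$ and $U$ may be used for the pair $(\gh,e^{w\om}u)$, so
the left side of \eqref{Ddef} is the same for both pairs. Since
$\wh r=e^\om r$ to leading order, $D_j(w)$ is covariant.

The derivative $\pa_y^ju$ first occurs in $F$ in the coefficient of
$r^{j-w}$, where it has the factor $c_i(w)$. By \eqref{lambda}, $\Pi_j$
multiplies it by
\begin{equation}\label{product}
\prod_{0\leq l<j,\ l\equiv j\ (2)}(\la_j-\la_l)=2^ii!\,\pi_j(w).
\end{equation}
This gives the leading coefficient.

For \eqref{fact1}, let $U^*$ be the value of $U/c_i(w)$ at $w=l-n/2$. Its
first $l$ coefficients vanish, and by \eqref{obstruction} the next is a
nonzero multiple of $P_{2l}u$. It solves the eigenvalue equation to the
same order as $U$. Hence it is a nonzero multiple of the formal
eigenfunction associated to $P_{2l}u$ and the weight $w-2l$. The factors of
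$\Pi_j$ with index $a\geq2l$ form the operator $\Pi_{j-2l}$ for that
weight. Apply these first. Each remaining factor then multiplies the
leading coefficient by $\la_j-\la_a=(j-a)(j+a+1-2l)$, which is nonzero
because $j+a$ is even.

For \eqref{fact2}, note that $w+n/2$ is a half-integer, so the $c_s(w)$ are
finite, and that $\la_{j-2l}=\la_j$. The function $\Pi_{j-2l}F$ lies in
$r^{j-2l-w}\cE$, and its leading coefficient $f$ is a nonzero multiple of
$D_{j-2l}(w)u$. Choose $E$ in this space with the same leading coefficient
and with
$$
(\De_S-\la_j)E=r^{j-w}\left(\ka_l\overline P_{2l}f+O(r^2)\right).
$$
Now apply the remaining factors of $\Pi_j$, which have indices
$j-2l,\ldots,j-2$. On $E$ they give a nonzero multiple of
$r^{j-w}\overline P_{2l}f$ to leading order. On $\Pi_{j-2l}F-E$, the
factors with index greater than $j-2l$ give an element of $r^{j-w}\cE$, and
the factor $\De_S-\la_{j-2l}$ annihilates its leading coefficient. This
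proves \eqref{fact2}.
\end{proof}

We turn to Green's identity. If a function $f$ has a Laurent expansion in
$r$, let $\Res_Wf$ be the coefficient of $\log(1/\epsilon)$ in its integral
over $W\cap\{\epsilon<r<r_0\}$ with respect to $g_+$. Define $\Res_S$ in
the same way. If a vector field $Z$ has a Laurent expansion, then so does
its flux through $\{r=\epsilon\}$, and this flux contains no logarithm. The
divergence theorem therefore gives
\begin{equation}\label{stokes}
\Res_W\dv Z=-\Res_S\langle Z,N\rangle .
\end{equation}
For the same reason, $\De_S$ is symmetric with respect to the pairing
$\Res_S(f_1f_2)$.

\medskip\noindent
{\it Proof of Theorem~\ref{families}}.
Only the last statement remains. Let $2k\leq n$ and $w=k-n/2$. The factors
of $\pi_j(w)$ are odd integers, so $B_j=D_j(w)/\pi_j(w)$ is defined and
monic for $j\leq2k-1$.

Let $U$ and $V$ be the formal eigenfunctions associated to $u$ and $v$.
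Since $2k-2w=n$, equation \eqref{obstruction} gives
$$
U\De_+V-V\De_+U=\ka_kr^n\left(uP_{2k}v-vP_{2k}u\right)+O(r^{n+2}).
$$
Apply \eqref{stokes} with $Z=U\nabla V-V\nabla U$ to obtain
\begin{equation}\label{flux}
\ka_k\int_M\left(uP_{2k}v-vP_{2k}u\right)=-\Res_S\left(U\,NV-V\,NU\right).
\end{equation}

On $r^{-w}\cE/r^{2k-w}\cE$, the operator $\De_S$ is annihilated by the
product of the $\De_S-\la_j$ over even $j<2k$, and these $\la_j$ are
distinct. So $U|_S$ is a sum of eigenvectors $U_j$ with eigenvalues
$\la_j$, $j$ even. Likewise, in $r^{1-w}\cE/r^{2k+1-w}\cE$, $NU$ is a sum
of eigenvectors $U_j$ with $j<2k$ odd. Comparison of leading coefficients
in the eigenvalue equation shows that $U_j\in r^{j-w}\cE$. The operator
$\Pi_j$ annihilates the earlier components, and the later ones vanish to
higher order. Hence \eqref{Ddef} and \eqref{product} give
\begin{equation}\label{component}
U_j=c_{\lfloor j/2\rfloor}\,r^{j-w}\left(B_ju+O(r^2)\right).
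\end{equation}

The pairing $\Res_S$ between the two quotient spaces is well defined,
because the neglected products are $O(r^{n+1})$. Eigenvectors with
different eigenvalues are orthogonal. So for $j$ even, $U_j$ pairs only
with $V_{2k-1-j}$. Their product is $O(r^{n-1})$, and its residue is the
integral over $\Si$ of its leading coefficient. By \eqref{component} and
\eqref{cc},
$$
\Res_S(U\,NV)=(-1)^k\ka_k\sum_{j\ \mathrm{even}}\int_\Si B_ju\,B_{2k-1-j}v .
$$
Substitution in \eqref{flux} gives \eqref{green}.
\stopthm

This includes the case $2k=n$, so the proof of Theorem~\ref{main} is
complete.

From now on $n=2k$ and $w=0$. We write $U_\om$ for the formal harmonic
function with boundary value $\om$. By \cite{FG1} there is a function
$L\in\log r+r^2\cE$, unique modulo $O(r^n)$, such that
\begin{equation}\label{L}
\De_+L=-n+\ka_kQ\,r^n+O(r^{n+2}).
\end{equation}
The difference $\wh L-L$ lies in $\cE$, has boundary value $\om$, and is
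harmonic modulo $O(r^n)$. Hence
\begin{equation}\label{Llaw}
\wh L=L+U_\om+O(r^n).
\end{equation}

\noindent
{\it Proof of Theorem~\ref{T}}.
We have $NL\in r\cE$ and $\De_S(L|_S)+n-1\in r^2\cE$. For $j$ odd, define
$T_j$ in the same way as $B_ju$, with $NL$ in place of $NU$. For $j\geq2$
even, $\Pi_j$ contains the factor $\De_S-\la_0=\De_S$. In this case define
$T_j$ in the same way as $B_ju$, with $\De_S(L|_S)+n-1$ in place of
$\De_S(U|_S)$. The $T_j$ are natural by \eqref{levels}, and \eqref{Tlaw}
follows from \eqref{Llaw} since $j<n$.

Since $U_1=1$, we have $B_j1=0$ for $j\geq1$. Taking $u=1$ and $v=\om$ in
\eqref{green} gives
$$
\int_MP_n\om+(-1)^k\int_\Si B_{n-1}\om=0 .
$$
So the left side of \eqref{total} is conformally invariant.

Now apply \eqref{stokes} with $Z=\nabla L$ and use \eqref{L}:
\begin{equation}\label{Lflux}
-n\Res_W1+\ka_k\int_MQ=-\Res_SNL .
\end{equation}
The constant function is an eigenvector of $\De_S$ with eigenvalue $\la_0$,
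so it pairs only with the component of $NL$ of index $n-1$. Thus
$$
\Res_SNL=c_{k-1}\int_\Si T_{n-1}=(-1)^k\ka_k\int_\Si T_{n-1}.
$$
On the other hand, $\Res_W1$ is the coefficient of $r^n$ in
$$
\Vol_{h_r}(M)-\int_\Si\int_0^{\phi(x,r)}\sqrt{\det h_r}\;dy\,dx .
$$
By the definition of $v_k$, the first term contributes
$(-2)^{-k}\int_Mv_k$. The second contributes the integral over $\Si$ of a
scalar of level $n-1$, which is natural by \eqref{levels} and which we call
$(-2)^{-k}b$. Since $n\ka_k^{-1}(-2)^{-k}=2^{k-1}k!\,(k-1)!$, this proves
\eqref{total}.

Finally, suppose that $g$ is locally conformally flat and $\Si$ is umbilic.
Then $\Si$ is a piece of a sphere in each flat chart. So the double of $M$
has a smooth flat conformal structure which is preserved by the reflection,
and we may compute with a metric invariant under the reflection. A natural
boundary scalar of odd level changes sign when the normal is reversed, so
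$T_{n-1}=0$ for this metric. On a closed locally conformally flat manifold,
the total $Q$-curvature is $\frac12(n-1)!\Vol(S^n)$ times the Euler
characteristic \cite{B}. The double has Euler characteristic $2\chi(M)$,
and the result follows.
\stopthm

On a closed manifold, the invariance of $\int_Mv_k$ follows from the fact
that the conformal variation of $v_k\,dv_g$ is a divergence, which is
Theorem 1.5 of \cite{G}. Equation \eqref{total} shows that the flux of this
divergence through $\Si$ is cancelled by the variation of the volume
between the wall and the cylinder over $\Si$.

\medskip\noindent
{\it Proof of Theorem~\ref{corners}}.
Extend each boundary hypersurface slightly and choose a wall for it. Let
$W$ be the region behind all the walls. They meet transversally for small
$r$, so over each face $F$ of dimension $d$ there is a face $S_F$ of $W$ of
dimension $d+1$. Every wall is orthogonal to $\{r=0\}$. Hence the Laplacian
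$\De_F$ of $S_F$ preserves $r^aC^\infty$ and multiplies the leading
coefficient by $a(a-d)$. For $d\geq1$, define a polynomial $q_d$ by
$$
1-z\,q_d(z)=\prod_{a=1}^{d-1}\Big(1-\frac{z}{a(a-d)}\Big).
$$

We define functions $G_F\in rC^\infty(S_F)$ by descending induction on $d$.
If $d=n-1$, set $G_F=NL$. Given $G_F$ with $d\geq1$, set
$E_F=q_d(\De_F)G_F\in rC^\infty(S_F)$. Then
\begin{equation}\label{split}
G_F=\De_FE_F+r^d\left(t_F+O(r)\right)
\end{equation}
for some function $t_F$ on $F$. For a face $F'$ of dimension $d-1$, set
$$
G_{F'}=-\sum_{F\supset F'}N_{F',F}E_F .
$$
The sum is over the faces of dimension $d$ containing $F'$, and $N_{F',F}$
is the inward unit normal of $S_{F'}$ in $S_F$. This normal is $r$ times a
smooth vector field, so $G_{F'}\in rC^\infty(S_{F'})$.

Take residues in \eqref{split} and apply the divergence theorem on $S_F$ as
in \eqref{stokes}. Summing over the faces of dimension $d$ gives
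$$
\sum_{\dim F=d}\Res_{S_F}G_F
=\sum_{\dim F=d}\int_Ft_F+\sum_{\dim F'=d-1}\Res_{S_{F'}}G_{F'} .
$$
A vertex $F'$ contributes nothing, since $G_{F'}=O(r)$ and the length
element of $S_{F'}$ is $O(r^{-1})\,dr$. Set $T_F=t_F/\ka_k$. Then
\eqref{Lflux}, with its right side summed over the walls, becomes
$$
\int_MQ+\sum_F\int_FT_F=n\ka_k^{-1}\Res_W1 .
$$

The construction is linear in $dL$. Applied to $U_\om$ in place of $L$, it
defines $B_F\om$ and gives
$$
\int_MP_n\om+\sum_F\int_FB_F\om=0 .
$$
Both $T_F$ and $B_F$ have level $d<n$, so by \eqref{levels} they depend
only on the jets of $g$ and of the hypersurfaces containing $F$. The law
for $T_F$ follows from \eqref{Llaw} and \eqref{split}, and the last display
then gives the conformal invariance. If $d=n-1$, the factors with even $a$
do not change the coefficient of $r^{n-1}$. So $t_F=c_{k-1}T_{n-1}$, which
means that $T_F=(-1)^kT_{n-1}$.
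\stopthm

Formula \eqref{Ddef} is easily evaluated in low levels, in any dimension.
Let $J$ be the trace of $\sP$, and let $\sP_b{}^b$ be its trace over
$T\Si$. From $h_r=g-\sP r^2+\cdots$ and $\phi=\frac12Hr^2+\cdots$, one
finds that $D_0(w)$ is restriction to $\Si$ and that
\[
\begin{split}
D_1(w)&=\pa_y+wH,\\
D_2(w)&=(3-n-2w)(\De+wJ)\\
&\quad+(n+2w-2)\Big[\Db+(3-n-2w)H\pa_y
+w\left(\sP_b{}^b+(1-w)H^2\right)\Big].
\end{split}
\]
At $w=1-n/2$, the operator $-D_1$ is the conformal Robin operator and
$-D_2$ is the restriction of $P_2$, in agreement with \eqref{fact1}. At
$w=(3-n)/2$ we have $D_2=-\overline P_2$, in agreement with \eqref{fact2}.
On the half-space, $D_2(w)=(3-n-2w)\pa_y^2+\Db$ is Juhl's second order
family. In even dimensions, the first of the boundary curvatures is
$T_1=-H$.

\end{document}
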